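\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sys}{\mathfrak S}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\area}{area}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition*}{Definition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Discreteness and computability of the systolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

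\begin{document}

\begin{abstract}
We prove that, in each dimension, the systolic volume of closed manifolds and of homology classes of groups takes only finitely many values below any given bound. This answers a question of Babenko and Balacheff, and shows that the infimum of the systolic volume over essential manifolds is attained and isolated. We also prove that the systolic volume of every closed orientable manifold of dimension at least three is a computable real number.
\end{abstract}

\maketitle

\section{Introduction}

Consider a group $G$ and a class $\ba\in H_m(G,\Z)$, with $m\geq2$. A \emph{geometric cycle} representing $\ba$ is a closed oriented $m$-dimensional pseudomanifold $X$ together with a map $f:X\to K(G,1)$ such that $f_*[X]=\ba$. If $g$ is a polyhedral Riemannian metric on $X$, we write $\sys_f(X,g)$ for the infimum of the lengths of the loops whose image under $f$ is not contractible. The following invariant is due to Gromov \cite[\S6]{Gro83}.

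\begin{definition*}
The systolic volume of $(G,\ba)$ is
$$
\Sys(G,\ba)=\inf_{(X,f,g)}\frac{\vol(X,g)}{\sys_f(X,g)^m}.
$$
\end{definition*}

The systolic volume $\Sys(M)$ of a closed connected manifold is the infimum of $\vol/\sys^m$ over its Riemannian metrics. For $m\geq3$ it equals the systolic volume of the image of $[M]$ in the homology of $\pi_1(M)$, see \cite{Bab06,Bru08,BB15}. To cover non-orientable manifolds, we allow the coefficients $\Z_w$ twisted by a character $w:G\to\{\pm1\}$. The pseudomanifold $X$ is then oriented with respect to $f^*\Z_w$. The word \emph{class} includes this case, and a class is called \emph{integral} when $w$ is trivial.

Gromov proved that the infimum $\sigma_m$ of $\Sys$ over the non-zero integral classes is positive. However, no positive value of $\Sys$ appears to be known in any dimension $m\geq3$, and little is known about the set of values. Babenko and Balacheff \cite{BB15} showed that its gaps have length at most $\sigma_m$. They also found infinitely many groups carrying an irreducible class, that is, a class not coming from a proper subgroup, of systolic volume at most $1$. This led them to ask whether irreducible orientable $m$-manifolds realize infinitely many systolic volumes below some bound \cite[\S4]{BB15}. Their conjecture on the growth of $\Sys(G,k\ba)$ has since been proved by Babenko and Sabourau \cite{BS24}. Here we answer the question on values, without any assumption of irreducibility or orientability.

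We say that $(\Gamma,\bb)$ \emph{dominates} $(G,\ba)$ if some homomorphism $\Gamma\to G$, compatible with the characters, sends $\bb$ to $\ba$. In this case $\Sys(G,\ba)\leq\Sys(\Gamma,\bb)$.

\begin{maintheorem}\label{th:finite}
Let $m\geq2$ and $T>0$. There is a finite set of $m$-dimensional classes $(\Gamma_i,\bb_i)$ of finitely presentable groups with the following property. Every $m$-dimensional class $(G,\ba)$ with $\Sys(G,\ba)\leq T$ is dominated by some $(\Gamma_i,\bb_i)$ such that
$$
\Sys(\Gamma_i,\bb_i)=\Sys(G,\ba).
$$
\end{maintheorem}

\begin{corollary*}
For $m\geq3$ and $T>0$, the systolic volume takes finitely many values in $[0,T]$ on the set of all closed $m$-manifolds, and on the set of all $m$-dimensional classes. In particular, there are an essential $m$-manifold $M_0$ and a number $\e_m>0$ such that every essential $m$-manifold $M$ satisfies
$$
\Sys(M)=\Sys(M_0)\qquad\text{or}\qquad\Sys(M)\geq\Sys(M_0)+\e_m.
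$$
Likewise, the infimum $\sigma_m$ is attained and isolated.
\end{corollary*}

The systolic volume thus behaves differently from the invariants with which it is usually compared. The volumes of closed hyperbolic $3$-manifolds have accumulation points, by the work of J{\o}rgensen and Thurston. Simplicial volumes are dense in $\R^+$ in every dimension $m\geq4$, by \cite{HL21}.

The closest earlier result is Gromov's bound on the simplicial height in terms of the systolic volume \cite[\S6.4]{Gro83}. It provides finitely many dominating classes, but with a loss in systolic volume, so it says nothing about accumulation of values. The point of Theorem \ref{th:finite} is that there is no loss. The dominating group is obtained from the nerve of a covering at a \emph{fixed} scale, by imposing relations which record the short loops at an \emph{arbitrarily fine} scale. The number of possible presentations does not depend on the fine scale.

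The same construction yields lower bounds which converge to the systolic volume. A real number is \emph{computable} if some algorithm, given a rational $\e>0$, returns a rational number within $\e$ of it.

\begin{maintheorem}\label{th:comp}
The systolic volume of every integral class of dimension $m\geq2$ is a computable real number. Hence so are $\sigma_m$ and the systolic volume of every closed orientable manifold of dimension $m\geq3$. Moreover, a single algorithm computes $\Sys(G,\ba)$ to any given precision from $m$, $G$ and $\ba$, when $G$ is finite or $G=\Z^m$.
\end{maintheorem}

The last assertion covers tori, lens spaces and odd-dimensional real projective spaces. No single algorithm can treat all manifolds, see Remark \ref{rem:undec}. We give no estimate of the running time. For comparison, simplicial volumes are shown in \cite{HL24} to be computable from above.

Babenko and Balacheff conjectured in \cite[\S5]{BB15} that all positive multiples of the fundamental class of $\T^m$ have the same systolic volume. We do not settle this conjecture, but we reduce it to one equality in each dimension, and we prove the rationality of the corresponding generating function.

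\begin{maintheorem}\label{th:torus}
For each $m\geq3$ there is an integer $D\geq1$ such that, for $k\geq1$, the number $\Sys(\Z^m,k[\T^m])$ depends only on $\gcd(k,D)$. It equals $\Sys(\T^m)$ whenever $k$ is prime to $D$, and it is smallest for $k=D$. In particular, the series $\sum_{k\geq1}\Sys(\Z^m,k[\T^m])z^k$ is a rational function.
\end{maintheorem}

Finally, the \emph{systolic area} $\sigma(G)$ of a finitely presentable group is the infimum of $\area/\sys^2$ over the finite Riemannian $2$-complexes with fundamental group $G$. Rudyak and Sabourau \cite{RS08} proved that a bound on $\sigma(G)$ leaves finitely many possibilities for $G$, up to free factors $\Z$. It is noted in \cite{BBB19} that finiteness of the set of values would follow from the conjectural identity $\sigma(G*\Z)=\sigma(G)$. We obtain it unconditionally.

\begin{maintheorem}\label{th:groups}
The systolic area of finitely presentable groups takes finitely many values in every bounded interval.
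\end{maintheorem}

\section{The systolic volume as a Plateau problem}\label{sec:plateau}

We allow geometric cycles to be disconnected. This does not change $\Sys(G,\ba)$, since the components can be joined by thin tubes, as in \cite[\S5.1]{BB15}. Metric balls are closed unless otherwise stated.

\subsection{The inscribed Riemannian volume}

Among the Euclidean norms that dominate the norm of a $k$-dimensional normed space, the one defined by John's ellipsoid has the least volume element. We use this element to measure volumes, as in \cite{Gro83,Iva09}.

Our chains are finite polyhedral chains with integer, possibly twisted, coefficients. They lie in polyhedra whose cells carry compatible norms. We denote by $|Z|$ the volume of a $k$-chain counted with multiplicities, and by $\mu_Z$ the associated measure. The following properties will be used.

\begin{itemize}
\item[(V1)] A $\lambda$-Lipschitz piecewise linear (PL) map multiplies $|Z|$ by at most $\lambda^k$.
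\item[(V2)] If $Z$ is a cycle and $h$ is a $1$-Lipschitz PL function, then
$$
\int_{t_1}^{t_2}\big|\partial\big(Z|_{\{h\leq t\}}\big)\big|\,dt\leq\mu_Z\{t_1<h<t_2\}.
$$
\item[(V3)] In a normed space, the cone with apex $p$ over a chain $Z$ supported in $B(p,r)$ has volume at most $2^{k+1}r|Z|$.
\item[(V4)] For $\mu_Z$-almost every $x$ and all small $r$, we have $\mu_Z(B(x,r))\geq\omega_kr^k$, where $\omega_k$ is the volume of the Euclidean unit ball.
\end{itemize}

Properties (V1) and (V4) follow from the definition. Property (V2) follows from the coarea formula for John's metric $g$ on each simplex, because the restriction of $g$ to a slice dominates the norm. For (V3), use the inequality $\|t(x-p)+v\|^2\leq2(r^2t^2+g(v,v))$.

In $\ell^N_\infty$ there is an explicit formula, compare \cite{BI95,Iva09}. The volume of a simple $m$-vector $\xi=\sum_J\xi_Je_J$ is
\begin{equation}\label{eq:john}
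\|\xi\|=\max\Big\{\Big(\sum_J\xi_J^2\prod_{j\in J}c_j\Big)^{1/2}\ \Big|\ c_j\geq0,\ \sum_{j=1}^Nc_j=m\Big\}.
\end{equation}
Indeed, the expression being maximized is the volume of $\xi$ for the quadratic form $\sum c_j\,dx_j^2$. On the plane of $\xi$, this form has trace at most $m$ with respect to John's metric, hence determinant at most $1$. By John's theorem it coincides with that metric for a suitable choice of the $c_j$. Observe that \eqref{eq:john} defines a norm on the whole of $\Lambda_m\R^N$.

\begin{lemma}\label{lem:real}
Let $Z$ be a polyhedral $m$-cycle in a polyhedron $Y$ with normed cells. Suppose that a map $\varphi:Y\to K(\Gamma,1)$ sends all loops of length less than $s$ to contractible loops, and that the coefficients of $Z$ are pulled back by $\varphi$. Then
$$
\Sys(\Gamma,\varphi_*[Z])\leq s^{-m}|Z|.
$$
\end{lemma}

\begin{proof}
Write $Z=\sum n_\sigma\sigma$ in a triangulation. Take $|n_\sigma|$ copies of each $\sigma$ and glue in pairs the faces which cancel in $\partial Z$. After subdivision we get a closed pseudomanifold $X$ and a PL map $F:X\to Y$ with $F_*[X]=Z$.

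Choose a polyhedral metric $g_0$ on $X$ so large that $F$ is non-expanding. On each $m$-simplex, choose a flat metric for which $F$ is non-expanding and whose volume is arbitrarily close to that of the image. This is possible even if $F$ is degenerate on the simplex. Interpolate between this metric and $g_0$ in a thin collar of the boundary of the simplex. For the resulting metric $g$, the map $F$ is still non-expanding, so $\sys_{\varphi\circ F}(X,g)\geq s$. The volume of $g$ is at most $|Z|+\e$, with $\e$ arbitrarily small.
\end{proof}

\subsection{A metric on Milnor's classifying space}

The following model is a variant of the cubical complexes of \cite[\S6]{Gro83}. Let $q\geq1$. Consider the $q$-tuples $u=(u_1,\dots,u_q)$ of finitely supported real functions on $G$, with the norm
$$
\|u\|=\max_i\|u_i\|_{\ell^1(G)}.
$$
Let $E_q$ be the set of those $u$ of norm $1/2$ for which each $u_i$ is a non-negative multiple of a Dirac mass. It is a complex of $\ell_\infty$-cubes, and topologically it is the join of $q$ copies of $G$. The group acts isometrically, and
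\begin{equation}\label{eq:disp}
\|u-\gamma u\|=1\qquad\text{for all }u\in E_q,\ \gamma\in G\setminus\{1\}.
\end{equation}
We endow $B_q=E_q/G$ with the quotient distance $d\leq1$. Balls of radius at most $1/4$ lift isometrically to $E_q$. The distance to a point is PL on each cube.

The principal covering $E_q\to B_q$ has a classifying map $B_q\to K(G,1)$. We say that a cycle of $B_q$ \emph{represents} $\ba$ if this map sends its class to $\ba$.

\begin{proposition}\label{prop:model}
The systolic volume $\Sys(G,\ba)$ is the infimum of $|Z|$ over all $q$ and all cycles $Z$ of $B_q$ representing $\ba$.
\end{proposition}

\begin{proof}
By \eqref{eq:disp}, loops of $B_q$ of length less than $1$ lift to loops. So Lemma \ref{lem:real} gives $\Sys(G,\ba)\leq|Z|$.

Conversely, let $(X,f,g)$ represent $\ba$, with $\sys_f(X,g)>1+6\theta$ for some $\theta>0$. Let $\hat X\to X$ be the principal $G$-covering defined by $f$. Choose $p_1,\dots,p_q\in\hat X$ whose orbits form a $\theta$-net, and set
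$$
u_i(x)(\gamma)=\min\Big\{\tfrac12,\ \big(\tfrac12+2\theta-d(x,\gamma p_i)\big)_+\Big\}.
$$
For fixed $i$, the supports of these functions are more than $2\theta$ apart. On a set of diameter less than $\theta$, one of the functions is identically $1/2$. Hence $u:\hat X\to E_q$ is equivariant and $1$-Lipschitz, and it sends each such set into one cube.

Interpolate $u$ linearly on finer and finer subdivisions of $X$ whose simplices have uniformly bounded shape. The interpolants are equivariant and eventually take values in $E_q$, so they define cycles $Z_j$ representing $\ba$. Their differentials are uniformly bounded. They converge to $du$ almost everywhere, by Rademacher's theorem. Since the volume \eqref{eq:john} is continuous and $du$ is non-expanding, we get $\limsup|Z_j|\leq\vol(X,g)$.
\end{proof}

\begin{remark}\label{rem:manifold}
We recall why $\Sys(M)=\Sys(\pi_1(M),\ba)$ for a closed manifold of dimension $m\geq3$, orientable or not, where $\ba$ is the image of its twisted fundamental class. One inequality is clear. For the other, let $Z=\sum n_\sigma\sigma$ represent $\ba$ in a triangulation of $B_q$. Increasing $q$, we may assume that $E_q$ is $(m+1)$-connected. The classifying map of $M$ then factors through $B_q$ and sends $[M]$ to $[Z]$.

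By the version of Hopf's trick in \cite[\S2]{Bru08}, see also \cite{Bab06}, this map is homotopic to a PL map into the $m$-skeleton which covers each open $m$-simplex $\sigma$ exactly $|n_\sigma|$ times. The construction in Lemma \ref{lem:real}, started from a smooth metric $g_0$, gives $\Sys(M)\leq|Z|$.
\end{remark}

\section{Regular cycles}\label{sec:regular}

The aim of this section is the following form of Gromov's theorem on regular geometric cycles. For integral classes, see \cite[6.4.A]{Gro83} and \cite{Bul15}. We include a proof, since we need twisted coefficients and explicit constants. It is based on Wenger's proof of the filling inequality \cite{Wen08}.

\begin{proposition}\label{prop:regular}
There is a constant $A$, computable from $m$, with the following property. Let $T\geq1$ and $0<\eta\leq1/4$, and let $\ba\neq0$ satisfy $\Sys(G,\ba)\leq T$. Then $\ba$ is represented by a cycle $Z$ in some $B_q$ such that
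\begin{enumerate}
\item $|Z|\leq\Sys(G,\ba)+\eta$;
\item for every $\rho\in[\eta,1/4]$, the set $\supp Z$ has a $\rho$-net with at most $AT\rho^{-m}$ points.
\end{enumerate}
\end{proposition}

\subsection{Technical lemmas}

\begin{lemma}\label{lem:cone}
Let $k\geq1$ and $r\leq1/4$. A $k$-cycle $Z$ supported in a ball $B(p,r)$ of $B_q$ bounds a chain supported in $B(p,3r)$ of volume at most $6^{k+1}r|Z|$.
\end{lemma}

\begin{proof}
Lift $Z$ to $E_q$ and take the linear cone with apex $p$. It lies in the convex set $W=\{\|u\|\leq1/2,\ \|u-p\|\leq1/4\}$. By (V1) and (V3), it suffices to find a $3$-Lipschitz PL map $W\to E_q$ which fixes $W\cap E_q$.

First replace each component $u_i$ by
$$
v_i(\gamma)=\Big(u_i(\gamma)-\sum_{\gamma'\neq\gamma}|u_i(\gamma')|\Big)_+.
$$
This is a $1$-Lipschitz retraction of $\ell^1(G)$ onto the set of non-negative multiples of Dirac masses. It fixes $0$ and $p$, so $1/4\leq\|v\|\leq1/2$. Then replace each $v_i=t\delta_\gamma$ by $\min\{2t,\ t+\frac12-\|v\|\}\,\delta_\gamma$. This second map is $3$-Lipschitz, takes values in $E_q$, and fixes $E_q$.
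\end{proof}

We prove the following statement by induction on $k$.

\smallskip
\noindent $(I_k)$ \emph{There are $v_k,C_k>0$, computable from $k$, such that every $k$-cycle $Z$ of $B_q$ with $|Z|\leq v_k$ bounds a chain of volume at most $C_k|Z|^{1+1/k}$, supported within distance $C_k|Z|^{1/k}$ of $\supp Z$.}
\smallskip

For $k=1$, apply Lemma \ref{lem:cone} to each component of $\supp Z$. Now let $k\geq2$ and assume $(I_{k-1})$. Choose $\alpha=\alpha_k\in(0,\omega_k)$ so small that
\begin{equation}\label{eq:alpha}
10^k\alpha\leq v_{k-1},\qquad C_{k-1}(10^k\alpha)^{1/(k-1)}\leq\tfrac12\,10^{-k}.
\end{equation}
Given a $k$-cycle $Z$, call a point $x\in\supp Z$ \emph{$R$-thin} if $\mu_Z(B(x,r))<\alpha r^k$ for some $r\in(0,R]$. The $R$-thin points form an open subset of $\supp Z$.

\begin{lemma}\label{lem:thin}
Let $R\leq1/4$, and let $\tau$ be the $\mu_Z$-measure of the set of $R$-thin points. Then $Z=Z'+\partial W$, where $W$ is supported within distance $R$ of $\supp Z$ and
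$$
|Z'|\leq|Z|-\tfrac14\,10^{-k}\tau,\qquad|W|\leq6^{k+1}R|Z|.
$$
\end{lemma}

\begin{proof}
Let $x$ be a thin point satisfying (V4). Start from a radius witnessing thinness, and divide it by $10$ until the defining inequality fails. We obtain $r_x\leq R/10$ with
$$
\mu_Z(B(x,r_x))\geq\alpha r_x^k,\qquad\mu_Z(B(x,10r_x))<10^k\alpha r_x^k.
$$
By Vitali's covering lemma, there are countably many disjoint balls $B(x_j,2r_j)$ of this kind such that the balls $B(x_j,10r_j)$ cover almost all thin points. We keep finitely many of them, with $\sum\alpha r_j^k\geq\frac12 10^{-k}\tau$.

By (V2), there is $t_j\in(r_j,2r_j)$ such that $Z_j=Z|_{B(x_j,t_j)}$ satisfies $|\partial Z_j|\leq10^k\alpha r_j^{k-1}$. By $(I_{k-1})$ and \eqref{eq:alpha}, we have $\partial Z_j=\partial F_j$, where $F_j$ is supported in $B(x_j,3r_j)$ and
$$
|F_j|\leq\tfrac12\alpha r_j^k\leq\tfrac12|Z_j|.
$$
Set $Z'=Z-\sum(Z_j-F_j)$. Then $|Z'|\leq|Z|-\frac12\sum\alpha r_j^k$. By Lemma \ref{lem:cone}, each cycle $Z_j-F_j$ bounds a chain in $B(x_j,9r_j)$ of volume at most $6^{k+1}R|Z_j|$. The sum of these chains is $W$.
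\end{proof}

\begin{proof}[Proof of $(I_k)$]
Choose $v_k$ so that $R=(2|Z|/\alpha)^{1/k}\leq1/4$. Every point of $\supp Z$ is then $R$-thin, and Lemma \ref{lem:thin} multiplies the volume by at most $1-\frac14 10^{-k}$. Iterate this step. The volumes and the radii decrease geometrically. So $Z$ is homologous to cycles $Z''$ of arbitrarily small volume, through chains satisfying bounds of the required form.

To finish, subdivide $B_q$ into cubes of small side $h$ and apply the deformation theorem of Federer and Fleming \cite{FF60}. Its proof proceeds by central projections inside each cube. It therefore preserves polyhedral chains and is not affected by twisted coefficients. It pushes $Z''$ onto a cycle of the $k$-skeleton of volume at most $C(q)|Z''|$. The chain swept out has volume at most $C(q)h|Z''|$ and stays within distance $C(q)h$ of $\supp Z''$. The new cycle is a combination of full $k$-cubes, so it vanishes if $C(q)|Z''|<h^k$. Choosing first $h$ and then $|Z''|$ small enough makes the contribution of this last step negligible.
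\end{proof}

In particular $\Sys(G,\ba)\geq v_m$ for $\ba\neq0$, which is Gromov's systolic inequality.

\subsection{Proof of Proposition \ref{prop:regular}}

Let $\delta>0$ be small in terms of $m$ and $\eta$. Choose $Z_0$ representing $\ba$ with $|Z_0|\leq\Sys(G,\ba)+\delta$. The cycle $Z'$ given by Lemma \ref{lem:thin} also represents $\ba$, so it has volume at least $\Sys(G,\ba)$. Hence the $\frac14$-thin points of $Z_0$ have measure at most $4\cdot10^m\delta$. Their complement $\Theta$ in $\supp Z_0$ is compact and non-empty.

Let $h$ be the distance to a finite $\frac\eta{20}$-net of $\Theta$. All points of $\supp Z_0$ with $h>\eta/20$ are thin. By (V2), there is $t\in(\eta/20,\eta/10)$ such that $Z_1=Z_0|_{\{h>t\}}$ satisfies
$$
|Z_1|=O(\delta),\qquad|\partial Z_1|=O(\delta/\eta).
$$
By $(I_{m-1})$, we have $\partial Z_1=\partial F$, where $F$ lies within distance $\eta/10$ of $\{h=t\}$ and $|F|\to0$ as $\delta\to0$. By $(I_m)$, the cycle $Z_1-F$ is a boundary. Thus $Z=Z_0-Z_1+F$ represents $\ba$, satisfies (1), and is supported within distance $\eta/5$ of $\Theta$.

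Consider points of $\supp Z$ at mutual distances greater than $\rho\geq\eta$. The nearest points of $\Theta$ are centres of disjoint balls of radius $\rho/4$, each of $\mu_{Z_0}$-measure at least $\alpha_m(\rho/4)^m$. Since $|Z_0|\leq2T$, this proves (2) with $A=2\cdot4^m/\alpha_m$. \qed

\section{Discreteness of the values of systolic volume}\label{sec:discrete}

In this section and the next, $T\geq1$ is an integer, and we fix
$$
r=\frac1{100},\qquad n=\lceil 200^mAT\rceil.
$$

\subsection{Frames and their types}

A \emph{frame} is a compact polyhedron $U\subset\ell_\infty^N$, with $N\geq n$ arbitrary, on which $\min_{j\leq n}x_j\leq r$. Its \emph{nerve} $K_0(U)$ is the simplicial complex formed by the non-empty sets $J\subset\{1,\dots,n\}$ for which some $x\in U$ satisfies $x_j\leq3r$ for all $j\in J$. Let
$$
\psi:U\to K_0(U)
$$
be the map whose barycentric coordinates are proportional to the numbers $(3r-x_j)_+$. Their sum is at least $2r$, so $\psi$ has a Lipschitz constant depending only on $n$.

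Let $0<s<1$. A cyclic sequence of vertices $(j_l)_{l\in\Z/100}$ is \emph{$s$-short} if there are points $x^l\in U$ with
$$
x^l_{j_l}\leq r,\qquad\|x^{l+1}-x^l\|\leq sr\qquad\text{for all }l.
$$
Consecutive vertices are then equal or adjacent, so the sequence is a closed edge path. Attach a disc to $K_0(U)$ along every $s$-short sequence. To make the result connected, join a new vertex to the least vertex of each component. Denote this complex by $K(U,s)$.

Although $U$, $N$ and $s$ are arbitrary, \emph{there are at most $2^{2^n+n^{100}}$ complexes $K(U,s)$}.

Let $w$ be a character of $\pi_1K(U,s)$, and let $Z$ be an $m$-cycle of $U$ with coefficients in $\psi^*\Z_w$. The \emph{type} of $Z$ is the triple $(K(U,s),w,\psi_*[Z])$. It defines a class $(\Gamma,\bb)$ of the finitely presentable group $\Gamma=\pi_1K(U,s)$.

\begin{lemma}\label{lem:type}
This class satisfies $\Sys(\Gamma,\bb)\leq s^{-m}|Z|$.
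\end{lemma}

\begin{proof}
Divide a loop of $U$ of length less than $s$ into $100$ arcs of equal length, with endpoints $x^l$. Choose $j_l$ with $x^l_{j_l}\leq r$. The sequence $(j_l)$ is $s$-short. Along the arc from $x^l$ to $x^{l+1}$ the coordinate $x_{j_l}$ is at most $2r$, so $\psi$ maps this arc into the open star of $j_l$. Open stars and their non-empty intersections are contractible. Hence the image of the loop is freely homotopic to the edge path $(j_l)$, which bounds a disc in $K(U,s)$. Now apply Lemma \ref{lem:real}.
\end{proof}

\begin{lemma}\label{lem:finite}
The set $\mathcal F$ of the types of all cycles $Z$ with $|Z|\leq T+1$, in all frames and for all $s$, is finite.
\end{lemma}

\begin{proof}
There are finitely many pairs $(K(U,s),w)$, so we may fix one, with nerve $K_0$. Choose piecewise smooth closed twisted $m$-forms on $K_0$ representing a basis of $H^m(K_0,\R_w)$. Since $\psi$ is uniformly Lipschitz, their periods over $\psi_*Z$ are bounded in terms of $K_0$, $w$ and $T$. The group $H_m(K_0,\Z_w)$ is finitely generated, so it has only finitely many elements with such periods.
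\end{proof}

\subsection{Almost extremal cycles in frames}

Let $\eta\leq10^{-3}$ be the inverse of a positive integer, and put
$$
s=1-700\eta,\qquad N=n+\lceil AT\eta^{-m}\rceil.
$$
A \emph{cubical set} is a union $U$ of $N$-cubes of the grid $\eta\Z^N$ contained in $[0,1]^N$. We write $U^+$ for its closed $\eta$-neighbourhood in $\ell^N_\infty$.

\begin{proposition}\label{prop:key}
Let $\ba\neq0$ and $\Sys(G,\ba)\leq T$. There are a cubical set $U$ for which $U^+$ is a frame, and a cycle $Z$ of $U$ with
$$
|Z|\leq\Sys(G,\ba)+\eta,
$$
whose type in $K(U^+,s)$ defines a class dominating $(G,\ba)$.
\end{proposition}

\begin{proof}
Let $Z_0$ be given by Proposition \ref{prop:regular}, and let $Y\subset B_q$ be its support. Choose $p_1,\dots,p_N\in Y$, with repetitions if necessary, so that the first $n$ points form an $\frac r2$-net of $Y$ and the whole family is an $\eta$-net. The map
$$
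u:Y\to[0,1]^N,\qquad u(y)=\big(d(y,p_j)\big)_{j\leq N},
$$
is PL and $1$-Lipschitz. Comparing with a point $p_j$ close to $y$ gives
\begin{equation}\label{eq:kur}
d(y,y')\leq\|u(y)-u(y')\|+2\eta.
\end{equation}
Let $U$ be the union of the cubes of $[0,1]^N$ which meet $u(Y)$. Every point of $U^+$ is within $2\eta$ of $u(Y)$. Since $r/2+2\eta\leq r$, the set $U^+$ is a frame.

\smallskip
\emph{A covering of the nerve.} Fix lifts $\hat p_j\in E_q$. If $i$ and $j$ are equal or adjacent in $K_0(U^+)$, some $y\in Y$ is within $3r+2\eta\leq4r$ of both $p_i$ and $p_j$. So there is $\gamma_{ij}\in G$ with
$$
\|\hat p_i-\gamma_{ij}\hat p_j\|\leq8r.
$$
By \eqref{eq:disp}, it is the only element for which this distance is less than $1/2$. As $16r<1/2$, we have $\gamma_{ij}\gamma_{jk}=\gamma_{ik}$ on every simplex. The $\gamma_{ij}$ are thus the transition functions, over the open stars, of a principal $G$-covering of $K_0(U^+)$.

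The preimage under $\psi\circ u$ of the open star of $j$ is $\{y\in Y\mid d(y,p_j)<3r\}$. Over this set, the covering $E_q\to B_q$ has the section with values near $\hat p_j$. The transition functions of these sections are again the $\gamma_{ij}$. Therefore the covering of the nerve pulls back under $\psi\circ u$ to the restriction of $E_q\to B_q$ to $Y$.

\smallskip
\emph{Short sequences have trivial holonomy.} Let $(j_l)$ be $s$-short, with associated points $x^l\in U^+$. Choose $y_l\in Y$ with $\|u(y_l)-x^l\|\leq2\eta$. Then $d(y_l,p_{j_l})\leq2r$, and \eqref{eq:kur} gives
$$
d(y_l,y_{l+1})\leq sr+6\eta=r-\eta.
$$
Lift these points successively to $\hat y_0,\dots,\hat y_{100}\in E_q$, with consecutive distances less than $r$. The points $\hat y_0$ and $\hat y_{100}$ lie in the same orbit, at distance less than $1$. By \eqref{eq:disp} they coincide.

Let $g_l\in G$ be the element with $\|\hat y_l-g_l\hat p_{j_l}\|\leq2r$. Then $g_{100}=g_0$, and
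$$
\|g_l\hat p_{j_l}-g_{l+1}\hat p_{j_{l+1}}\|\leq5r.
$$
Hence $\gamma_{j_lj_{l+1}}=g_l^{-1}g_{l+1}$, and the product of these elements along the sequence is trivial.

\smallskip
The covering therefore extends to $K(U^+,s)$. Let $\varphi:\pi_1K(U^+,s)\to G$ be its holonomy. We equip $K(U^+,s)$ with the character $w\circ\varphi$, where $w$ is the character of $\ba$. By the identification of coverings above, $Z=u_*Z_0$ is a cycle of $U$ with the corresponding coefficients, and $\varphi$ sends the class defined by $\psi_*[Z]$ to $\ba$. In the twisted case the choice of base points may introduce a sign, which we remove by replacing $Z$ with $-Z$. Finally $|Z|\leq|Z_0|$ by (V1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:finite}]
We may assume that $T$ is an integer. Take the classes defined by the types in $\mathcal F$. Add the zero class of the trivial group, which dominates every zero class.

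Let $\ba\neq0$ with $\Sys(G,\ba)\leq T$. By Proposition \ref{prop:key} and Lemma \ref{lem:type}, for every $\eta$ one of these classes $(\Gamma,\bb)$ dominates $(G,\ba)$ and satisfies
$$
\Sys(G,\ba)\leq\Sys(\Gamma,\bb)\leq(1-700\eta)^{-m}\big(\Sys(G,\ba)+\eta\big).
$$
By Lemma \ref{lem:finite}, the same class occurs for a sequence of values of $\eta$ tending to $0$. For this class $\Sys(\Gamma,\bb)=\Sys(G,\ba)$.
\end{proof}

The corollary in the introduction follows from Theorem \ref{th:finite}, Remark \ref{rem:manifold} and the positivity of the systolic volume of essential manifolds.

\section{Computability of the systolic volume}\label{sec:comp}

All classes and chains are now untwisted. There are finitely many cubical sets for each $\eta$. So it remains to solve a Plateau problem in each of them, with a guaranteed error. An algorithm with guaranteed error for Euclidean area in codimension one is given in \cite{PP17}. We need arbitrary codimension and the volume \eqref{eq:john}.

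\subsection{Effective polyhedral approximation}

We view an $m$-current $S$ of finite mass in $\R^N$ as a measure with values in $\Lambda_m\R^N$. We write $|S|$ for its total variation with respect to the norm \eqref{eq:john}. This extends the previous notation and is comparable to the mass $\mathbf M(S)$. As \eqref{eq:john} is a norm, $|S|$ is weakly lower semicontinuous and does not increase under convolution with a probability measure.

We use three classical facts about integral currents \cite{FF60,Fed69}. The letters $C$ and $C'$ denote constants computable from $N$ and $m$.

\begin{itemize}
\item[(a)] Every integral $m$-cycle can be written $S=Q+\partial R$, where $Q$ is an integer combination of $m$-cubes of the grid $h\Z^N$ and $R$ is an integral current. Here $|Q|\leq C|S|$ and $\mathbf M(R)\leq Ch|S|$, and both are supported within distance $Ch$ of $\supp S$. See \cite[4.2.9]{Fed69}.
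\item[(b)] In a compact polyhedron, integral currents compute the ordinary homology. A sequence of integral cycles of bounded mass has a subsequence which converges weakly to an integral cycle, and whose terms are eventually homologous to it. See \cite[4.2.17, 4.4.1--4.4.2]{Fed69}.
\item[(c)] An integral cycle $S$ is a weak limit of polyhedral cycles $P_i$ with rational vertices, supported in any prescribed neighbourhood of $\supp S$, such that $|P_i|\to|S|$.
\end{itemize}

Let us explain (c). The approximation theorem \cite[4.2.20]{Fed69} gives a polyhedral chain $P$ and a $C^1$ diffeomorphism $f$ such that $P-f_*S$ and its boundary have small mass. The map $f$ is uniformly close to the identity, with bi-Lipschitz constant close to $1$. The deformation theorem \cite[4.2.9]{Fed69}, applied to $P-f_*S$, gives a polyhedral chain of small mass with boundary $\partial P$. Subtracting it from $P$, we obtain polyhedral cycles converging weakly to $S$, with masses converging to $\mathbf M(S)$. Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP00} then gives the convergence of $|\cdot|$. A small perturbation makes the vertices rational.

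\begin{lemma}\label{lem:effective}
There is an algorithm which, given $m$, $\eta$, a cubical set $U$ and an integer $V$, returns a finite set $\mathcal L(U)$ of polyhedral $m$-cycles of $U^+$ with rational vertices, with the following property. Every polyhedral $m$-cycle $Z$ of $U$ with $|Z|\leq V$ is homologous in $U^+$ to some $P\in\mathcal L(U)$ with $|P|\leq|Z|+\eta$.
\end{lemma}

\begin{proof}
Let $\mathcal Q_k$ be the finite set of the $m$-cycles of $U^+$ which are integer combinations of cubes of the grid $4^{-k}\Z^N$, have volume at most $CV$, and lie within distance $\eta/2$ of $U$. Let $\rho_k$ be the uniform probability measure on $[0,2^{-k}]^N$.

For $k$ beyond a computable bound, (a) gives $Z=Q+\partial R$, where $Q\in\mathcal Q_k$ is homologous to $Z$ in $U^+$ and $\mathbf M(R)\leq CV4^{-k}$. The gradient of the density of $\rho_k$ is a measure of mass at most $2N\cdot2^k$. Therefore
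\begin{equation}\label{eq:mollify}
|Q*\rho_k|\leq|Z*\rho_k|+|\partial(R*\rho_k)|\leq|Z|+C'V2^{-k}\leq|Z|+\eta/2,
\end{equation}
again for all $k$ beyond a computable bound $k_0$.

We claim that, for all large $k$, each $Q\in\mathcal Q_k$ is homologous in $U^+$ to a rational polyhedral cycle $P$ with
\begin{equation}\label{eq:test}
|P|<|Q*\rho_k|+\eta/2.
\end{equation}
Suppose that $Q_k\in\mathcal Q_k$ is a counterexample for infinitely many $k$. By (b), we may assume that the $Q_k$ converge weakly to an integral cycle $S$ and are homologous to it in $U^+$. The currents $Q_k*\rho_k$ also converge weakly to $S$, so
$$
|S|\leq\liminf|Q_k*\rho_k|.
$$
The support of $S$ lies in the interior of $U^+$. By (c) and (b), there is a rational polyhedral cycle $P$ homologous to $S$ in $U^+$ with $|P|<|S|+\eta/4$. It satisfies \eqref{eq:test} with $Q=Q_k$ for large $k$, a contradiction.

Whether two rational polyhedral cycles are homologous in $U^+$ is decidable. The numbers $|P|$ and $|Q*\rho_k|$ can be computed to any precision, the latter because $Q*\rho_k$ has a piecewise polynomial density with rational data. So the strict inequality \eqref{eq:test}, when true, is verified in finite time.

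The algorithm examines in parallel all $k\geq k_0$ and all assignments $Q\mapsto P$ defined on $\mathcal Q_k$. It stops when it has verified, for one assignment, that each $P$ is homologous to its $Q$ and satisfies \eqref{eq:test}. This happens by the claim. The cycles $P$ of that assignment form the required set, by \eqref{eq:mollify}.
\end{proof}

\subsection{Proof of Theorem \ref{th:comp}}

We may assume that $\ba\neq0$. Fix an integer $T\geq\Sys(G,\ba)$. Let $\mathcal D\subset\mathcal F$ be the set of the untwisted types whose classes dominate $(G,\ba)$. This set is finite and independent of the precision, so it can be written into the program.

Given $\eta$, list the cubical sets $U$ for which $U^+$ is a frame. For each of them compute $K(U^+,s)$, which amounts to deciding finitely many systems of linear inequalities. Compute also $\mathcal L(U)$, with $V=T+1$. Then determine the type of each $P\in\mathcal L(U)$. To do so, subdivide $P$ into simplices of diameter at most $r$, and send each vertex $x$ to an index $j\leq n$ with $x_j\leq r$. This is a simplicial map homotopic to $\psi$.

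Let $\lambda_\eta$ be the least volume of a cycle $P$ in these lists whose type belongs to $\mathcal D$. It can be computed to any precision. Lemma \ref{lem:type} bounds it from below. Proposition \ref{prop:key} and Lemma \ref{lem:effective} show that it exists and bound it from above:
$$
(1-700\eta)^m\,\Sys(G,\ba)\leq\lambda_\eta\leq\Sys(G,\ba)+2\eta.
$$
Thus $|\lambda_\eta-\Sys(G,\ba)|\leq(700mT+2)\eta$, and $\Sys(G,\ba)$ is computable. This applies to orientable manifolds by Remark \ref{rem:manifold}, and to $\sigma_m$ because it is attained.

The class $(G,\ba)$ enters the algorithm only through $T$ and through the test for domination. A value of $T$ is obtained from any triangulated representative of $\ba$. If $G$ is finite, domination is decided by listing all homomorphisms to $G$ and computing the induced maps to the bar complex. If $G=\Z^m$, it is decided by computing cup products, according to Lemma \ref{lem:degree} below. \qed

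\begin{remark}\label{rem:undec}
For $m\geq4$, no algorithm computes $\Sys(M)$ within $\sigma_m/3$ from a triangulation of an arbitrary closed orientable $m$-manifold. Indeed, let $H$ be a finitely presented group with unsolvable word problem. For a word $x$, put
$$
G_x=\langle H,t\mid[t,x]\rangle\times\Z^{m-2}.
$$
The elements $x$ and $t$ and the last factor define a map $\T^m\to K(G_x,1)$. Its class vanishes if $x=1$. Otherwise it is non-zero, by the Mayer--Vietoris sequence of the HNN extension and the K\"unneth formula. Surgery on $\T^m$ effectively produces a manifold $M_x$ with fundamental group $G_x$ representing this class. Then $\Sys(M_x)=0$ if $x=1$, and $\Sys(M_x)\geq\sigma_m$ otherwise.
\end{remark}

\section{Systolic volume of multiple classes}

By Theorem \ref{th:finite}, a bounded sequence $\Sys(G,k\ba)$ takes finitely many values. Szeg\H{o} \cite{Sze22} proved that a power series with finitely many distinct coefficients either has eventually periodic coefficients, or has the unit circle as a natural boundary. We obtain the following dichotomy. By \cite[\S6]{BB15}, it applies to the fundamental classes of graded nilmanifolds.

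\begin{corollary}
If the sequence $\Sys(G,k\ba)$ is bounded, then either it is eventually periodic, or the series $\sum_{k\geq1}\Sys(G,k\ba)z^k$ has the unit circle as a natural boundary.
\end{corollary}

For tori, the next lemma shows that the first alternative holds.

\begin{lemma}\label{lem:degree}
Let $\Gamma$ be finitely generated and $\bb\in H_m(\Gamma,\Z)$. Let $d\geq0$ be the greatest common divisor of the numbers $\langle x_1\cup\dots\cup x_m,\bb\rangle$, where the $x_i$ run over a basis of $H^1(\Gamma,\Z)$. Then $(\Gamma,\bb)$ dominates $(\Z^m,k[\T^m])$ if and only if $k\in d\Z$.
\end{lemma}

\begin{proof}
A homomorphism $\Gamma\to\Z^m$ is an $m$-tuple $(x_1,\dots,x_m)$ of elements of $H^1(\Gamma,\Z)$. It sends $\bb$ to $\langle x_1\cup\dots\cup x_m,\bb\rangle[\T^m]$. It is therefore enough to show that an integral multilinear form $\omega$ with coprime coefficients takes the value $1$.

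This is clear for linear forms. In general, the linear map $x\mapsto\omega(x,\cdot,\dots,\cdot)$ has a matrix with coprime entries. By the Smith normal form, it sends some $x$ to a form with coprime coefficients. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:torus}]
Every multiple of $[\T^m]$ is dominated by $[\T^m]$. Apply Theorem \ref{th:finite} with $T=\Sys(\T^m)$, and keep the integral classes $(\Gamma_i,\bb_i)$. Let $d_i$ be the associated integers of Lemma \ref{lem:degree}. For $k\geq1$ we get
$$
\Sys(\Z^m,k[\T^m])=\min\{\Sys(\Gamma_i,\bb_i)\mid d_i\text{ divides }k\}.
$$
All the assertions follow, with $D$ the least common multiple of the non-zero $d_i$.
\end{proof}

The conjecture of \cite{BB15} on tori is thus equivalent to the single equality $\Sys(\Z^m,D[\T^m])=\Sys(\T^m)$.

\section{Systolic area of groups}

Theorem \ref{th:groups} is a consequence of the following more precise statement.

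\begin{proposition}
For every $T$ there is a finite set $\mathcal H$ of finitely presentable groups such that every finitely presentable $G$ with $\sigma(G)\leq T$ splits as $G=H*F$, where $H\in\mathcal H$, the group $F$ is free, and $\sigma(H)=\sigma(G)$.
\end{proposition}

We use the following facts from \cite{RS08}.
\begin{itemize}
\item Piecewise flat metrics suffice to define $\sigma(G)$. For such metrics, the level sets of the distance to a finite set are semialgebraic, and are finite graphs.
\item A ball of radius less than $\sys/2$ has trivial image in the fundamental group.
\item A group which is not free has systolic area at least $\pi/16$.
\item The nerve of a finite covering by open balls of radius $\sys/6$ has the same fundamental group as the complex.
\item A connected graph of length $\ell$ is the base of a spherical cone, which we call its \emph{cap}, of area $\ell^2/\pi$ and height $\ell/2$. The cap does not shorten distances between points of the graph.
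\end{itemize}

\begin{proof}
We may assume that $G$ is not free. Let $\delta>0$ be small. Let $X$ be a piecewise flat $2$-complex with fundamental group $G$, systole $1$ and area at most $\sigma(G)+\delta$.

Consider a ball $B$ of radius less than $1/2$, with boundary sphere $S$. Remove the corresponding open ball, cap each component of $S$, and join the apices to a new vertex by edges of length $1$. The new complex is homotopy equivalent to $X/B$, so its fundamental group is still $G$. A loop of length less than $1$ can be pushed off the new edges and the caps without being lengthened. So the systole is still at least $1$. This operation can be performed on several disjoint balls.

Call $x\in X$ thin if $\area B(x,\rho)<10^{-4}\rho^2$ for some $\rho\leq1/4$. Repeat the proof of Lemma \ref{lem:thin}, with $k=2$ and $\alpha=10^{-4}$, using the above operation in place of the fillings $F_j$. It lowers the area by at least $1/400$ of the area of the thin set. Hence the thin set has area at most $400\delta$.

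Let $r=1/100$, and let $P$ be a maximal set of non-thin points at mutual distances greater than $r$. It is non-empty, and its cardinality is bounded in terms of $T$. Let $h$ be the distance to $P$. All points with $h>r$ are thin. By the coarea formula, for some $t\in(r,2r)$ the graph $\{h=t\}$ has length $O(\delta)$.

Attach a cap to $X$ along each component of this graph. This changes neither the fundamental group nor the systole. Let $X_-$ and $X_+$ be the unions of the caps with $\{h\leq t\}$ and $\{h\geq t\}$ respectively. Their intersection has contractible components. By van Kampen's theorem, $G$ is the free product of a free group and of the fundamental groups of the components of $X_-$ and $X_+$. In particular these groups inject into $G$, so each component has systole at least $1$.

The area of $X_+$ is $O(\delta)$, so its components have free fundamental groups. Therefore $G=H*F$, where $F$ is free and $H$ is the free product of the fundamental groups of the components of $X_-$. Taking wedge sums, we obtain
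$$
\sigma(G)\leq\sigma(H)\leq\area(X_-)\leq\sigma(G)+O(\delta).
$$
The complex $X_-$ is covered by the open balls of radius $1/6$, for its own metric, centred at the points of $P$. By the statement on nerves, $H$ belongs to a finite set $\mathcal H$ depending only on $T$. The same group $H$ occurs for a sequence of values of $\delta$ tending to $0$, and then $\sigma(H)=\sigma(G)$.
\end{proof}

\end{document}
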